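\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\Prob{{\rm Prob}}
\newcommand{\sch}[1]{{\rm Schur}_{#1}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{About the failure of the approximation property for an amalgamated
free product of two copies of $SL_2$ over a locally finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We define Schur--Cauchy sequences of measures on a discrete group, and
construct one on an amalgamated free product $\Gamma$ of two locally finite
groups over an abelian subgroup. It follows that the approximation property
(AP) of Haagerup and Kraus is not preserved by amalgamated free products or
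by HNN extensions, even of amenable groups. The group $\Gamma$ is finitely
generated, and none of its non-trivial quotients has the AP. We also prove
that $\Gamma$ is bi-exact. Thus bi-exactness does not imply the AP, and there
is a solid II$_1$ factor without the weak* operator approximation property.
\end{abstract}

\section{Introduction}

U.~Haagerup and J.~Kraus introduced the approximation property (AP) and
proved that it passes to subgroups and to extensions \cite{HK}. M.~Daws,
J.~Krajczok and C.~Voigt proved that it passes to free products \cite{DKV}.
The AP lies between weak amenability and exactness (see \cite{BO,Ver}), and
for these two properties the effect of amalgamation over an infinite subgroup
is known. Exactness is always preserved, by a theorem of K.~Dykema \cite{Dyk}.
Weak amenability is not: the group $\Z^2\rtimes SL_2(\Z)$ is an amalgam of two
virtually abelian groups, and it is not weakly amenable \cite{Haa}. This group
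does have the AP, being an extension. So the following question is left.

\medskip\noindent
{\bf Question 1.} Does an amalgamated free product of two groups with the AP
have the AP? Is this true at least for two amenable groups?
\medskip

The first exact groups without the AP were found by V.~Lafforgue and M.~de la
Salle \cite{LdlS}. Their examples and the later ones
\cite{HdL,Liao2,LSW} are lattices in higher rank groups or in higher rank
buildings. At the other extreme are the bi-exact groups of N.~Ozawa, which
behave like groups of rank one. Hyperbolic groups are bi-exact and weakly
amenable \cite{OzSolid,OzHyp}. The group $\Z^2\rtimes SL_2(\Z)$ is bi-exact
too \cite{OzEx}, so bi-exactness does not imply weak amenability.

\medskip\noindent
{\bf Question 2.} Does every bi-exact group have the AP?
\medskip

To our knowledge both questions have remained open. We answer them in the
negative, with a single explicit group (Theorems~\ref{main} and
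\ref{biexact}).

Let us fix the notation. For a finitely supported function $f$ on a discrete
group $\Gamma$, $\|f\|$ is its norm in $C^*_r(\Gamma)$. For
$c:\Gamma\to\C$ we put
$$f(c)=\sum_{g\in\Gamma}f(g)c(g),\qquad
\|\sch{c}\|=\sup\{\|cf\|: f\in\C\Gamma,\ \|f\|\leq1\},$$
where $cf$ is the pointwise product. The uniform probability measure on a
finite set $S$ is denoted by $m_S$.

\begin{defi}\label{cauchy}
A sequence $(\mu_j)$ of finitely supported probability measures on $\Gamma$
is Schur--Cauchy if $\max_g\mu_j(g)\to0$ and there are numbers
$\delta_j\to0$ with the following property. For every function $c$ with
$\|\sch{c}\|<\infty$ there is $c_\infty\in\C$ such that
$$|\mu_j(c)-c_\infty|\leq\delta_j\|\sch{c}\|\quad\text{for all }j.$$
\end{defi}

Let $k_j\subset\overline{\F}_2$ be the field with $q_j=2^{2^j}$ elements, and
let $k=\bigcup_jk_j$. The group $SL_2(k)$ is simple and locally finite, hence
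amenable. Write
$$u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad x\in k.$$
Let $A$ and $B$ be two copies of $SL_2(k)$. For an automorphism $\theta$ of
the additive group of $k$, let
$$\Gamma_\theta=A*_LB$$
be the amalgamated free product in which $u(x)\in A$ is identified with
$u(\theta(x))\in B$. The amalgamated subgroup $L\simeq(k,+)$ is abelian of
exponent $2$.

\begin{thm}\label{main}
For the automorphism $\theta$ constructed in section 3, the group
$\Gamma=\Gamma_\theta$ is finitely generated and carries a Schur--Cauchy
sequence. Every homomorphism from $\Gamma$ to a discrete group with the AP is
trivial. In particular $\Gamma$ does not have the AP.
\end{thm}

\begin{thm}\label{biexact}
The same group $\Gamma$ is bi-exact.
\end{thm}

\begin{cor}\label{consequences}
\begin{enumerate}
\item There are two finitely generated amenable groups, with a common
finitely generated subgroup, whose amalgamated free product does not have the
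AP.
\item Some HNN extension of $SL_2(k)$ does not have the AP.
\item The von Neumann algebra of $\Gamma$ is a solid II$_1$ factor without the
weak* operator approximation property. It is an amalgamated free product of
two hyperfinite II$_1$ factors over an abelian subalgebra.
\end{enumerate}
\end{cor}

\noindent
{\bf Remark.} The choice of $\theta$ matters. If $\theta(k_j)=k_j$ for
infinitely many $j$, then $\Gamma_\theta$ is an increasing union of amalgams
of finite groups. These are virtually free, so $\Gamma_\theta$ is weakly
amenable. Note also that no $\Gamma_\theta$ has an infinite subgroup with
property (T). Such a subgroup would fix a vertex of the Bass--Serre tree, and
would therefore be amenable.
\medskip

The idea of the proof of Theorem~\ref{main} comes from B.~Liao's work on the
lattice $Sp_4(\F_q[\pi^{-1}])$ \cite{Liao}, which builds on the work of
Lafforgue \cite{Laf}. Liao exhibits pairs of probability measures, carried by
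a finite subgroup, whose difference has a very small $C^*_r$ norm. A bounded
multiplier then has almost the same average for the two measures. Using two
families of finite subgroups in turn, he follows a zigzag to infinity along
which these errors are summable. To pass from one family to the other, he
assumes that the multiplier is biinvariant under a maximal compact subgroup of
the ambient algebraic group.

Here there is no ambient group and no invariance assumption. Our measures are
products $m_S*m_{S'}$, where $S\subset A$ and $S'\subset B$ are finite
subgroups. The measure $m_{S'}$ is invariant under $S'\cap L$, and this
invariance is enough to enlarge $S$ at a small cost. The enlarged group meets
$L$ in a larger subgroup, which in turn allows us to enlarge $S'$. The
automorphism $\theta$ is chosen so that this never stops.

Several other ingredients have precedents. Enlarging one factor at a time in a
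product of averaging operators is the method of I.~Oppenheim for $SL_n(\Z)$
\cite{Opp}. Proposition~\ref{explicit} estimates an angle between two
subgroups, in the sense used in \cite{EJ}. Amalgams of locally finite groups
which embed in no locally finite group go back to B.~H.~Neumann \cite{Neu}.
The subspaces $W_j$ below are built from scattered subspaces, which are
familiar in finite geometry \cite{BL}. The proof of Theorem~\ref{biexact}
relies on Ozawa's criteria for amenability of actions.

In section 2 we show that a Schur--Cauchy sequence obstructs the AP, and we
deduce Corollary~\ref{consequences}. Theorem~\ref{main} is proved in section 3
and Theorem~\ref{biexact} in section 4.

\section{An obstacle to the approximation property}

Let $\Lambda$ be a discrete group. The space $M_0A(\Lambda)$ consists of the
functions $c$ which can be written
$c(h^{-1}g)=\langle\xi(g),\eta(h)\rangle$, where $\xi,\eta$ are bounded maps
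from $\Lambda$ to a Hilbert space. The norm $\|c\|_{M_0A}$ is the infimum of
$\sup\|\xi\|\sup\|\eta\|$. It equals the completely bounded norm of
multiplication by $c$ on $C^*_r(\Lambda)$ (see \cite[Appendix D]{BO}). Hence,
for every homomorphism $\rho:\Gamma\to\Lambda$,
\begin{equation}\label{pullback}
\|\sch{c\circ\rho}\|\leq\|c\circ\rho\|_{M_0A}\leq\|c\|_{M_0A}.
\end{equation}
Let $Q(\Lambda)$ be the closure of $\ell^1(\Lambda)$ in $M_0A(\Lambda)^*$. The
group $\Lambda$ has the AP if there is a net $(c_i)$ of finitely supported
functions such that $m(c_i)\to m(1)$ for every $m\in Q(\Lambda)$ \cite{HK}.

\begin{prop}\label{obstacle}
Let $(\mu_j)$ be a Schur--Cauchy sequence on $\Gamma$, and let
$\rho:\Gamma\to\Lambda$ be a homomorphism such that the image measures
$\rho_*\mu_j$ tend to $0$ pointwise. Then $\Lambda$ does not have the AP.
\end{prop}

\noindent{\bf Proof.} By \eqref{pullback}, for $c\in M_0A(\Lambda)$,
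$$|\rho_*\mu_i(c)-\rho_*\mu_j(c)|\leq(\delta_i+\delta_j)\|c\|_{M_0A}.$$
So $\rho_*\mu_j$ converges in $Q(\Lambda)$ to some $m$. We have $m(1)=1$,
because the $\mu_j$ are probability measures. We have $m(c)=0$ for every
finitely supported $c$, because $\rho_*\mu_j\to0$ pointwise. This contradicts
the AP. \qed

\noindent
{\bf Remark.} Definition~\ref{cauchy} does not involve complete boundedness.
For finitely supported $c$ it gives $|\mu_j(c)|\leq\delta_j\|\sch{c}\|$. So a
net of finitely supported functions with $\|\sch{c_i}\|$ bounded cannot
converge pointwise to $1$.
\medskip

\noindent{\bf Proof of Corollary~\ref{consequences} by Theorems~\ref{main} and
\ref{biexact}.}

1. We use a form of the Neumann--Neumann embedding into wreath products. Let
$\tau$ be the permutation $(i,j)\mapsto(i,j+1)$ of $\Z^2$. Let $\sigma$ be the
permutation which sends $(i,0)$ to $(i+1,0)$ and fixes the other rows. They
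generate a metabelian group $R\simeq\Z\wr\Z$. Enumerate $L=\{l_n\}$ and
$A=\{a_n\}$, and define $\varphi_L\in L^{\Z^2}$ and $\varphi_A\in A^{\Z^2}$ by
$$\varphi_L(i,4^n)=l_n,\qquad\varphi_A(i,2\cdot4^n)=a_n\qquad(i\geq0),$$
all other values being $1$. Define $\varphi_B$ in the same way as $\varphi_A$.
Put
$$\hat L=\langle\varphi_L,R\rangle\subset L^{\Z^2}\rtimes R,\qquad
\hat A=\langle\varphi_A,\hat L\rangle\subset A^{\Z^2}\rtimes R,\qquad
\hat B=\langle\varphi_B,\hat L\rangle\subset B^{\Z^2}\rtimes R.$$

Let $\psi$ be a translate of $\varphi_L$ or $\varphi_A$ by a power of $\tau$.
Then $\psi\cdot\sigma(\psi)^{-1}$ equals $\psi(0,0)$ at the origin and $1$
elsewhere. So $\hat L$, $\hat A$ and likewise $\hat B$ contain the copies of
$L$, $A$ and $B$ placed at the origin. This gives a non-trivial homomorphism
$\Gamma\to\hat A*_{\hat L}\hat B$, and by Theorem~\ref{main} this amalgam does
not have the AP.

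It remains to see that $\hat A$ and $\hat B$ are amenable. Take finitely many
$R$-translates of $\varphi_L$ and $\varphi_A$. Two distinct translates of the
set of powers of $2$ have finite intersection. Hence, outside a finite set of
rows, any two of our functions are equal or have disjoint supports. On each of
the remaining rows they are step functions with values in a finite subgroup of
$A$. So they generate a subgroup of the product of an abelian group and a
finite group. It follows that the normal closure of $\{\varphi_L,\varphi_A\}$
in $\hat A$ is amenable. The quotient is $R$, so $\hat A$ is amenable. The
same argument applies to $\hat B$.

2. Consider $\langle SL_2(k),t\mid t^{-1}u(x)t=u(\theta(x)),\ x\in k\rangle$.
The maps $a\mapsto a$ on $A$ and $b\mapsto tbt^{-1}$ on $B$ define a
non-trivial homomorphism from $\Gamma$ to this group.

3. By Theorem~\ref{main}, $\Gamma$ has no proper subgroup of finite index. So
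an element with a finite conjugacy class is central. The centre of $\Gamma$
lies in $L$, hence in the centre of $A$, which is trivial. Therefore the von
Neumann algebra of $\Gamma$ is a II$_1$ factor. It is solid because $\Gamma$
is bi-exact \cite{OzSolid}, \cite[Chapter 15]{BO}. The von Neumann algebra of
a discrete group has the weak* operator approximation property if and only if
the group has the AP \cite[Theorem 2.1]{HK}. Finally $A$ and $B$ are infinite,
simple and locally finite, so their von Neumann algebras are hyperfinite
II$_1$ factors. \qed

\section{Proof of Theorem~\ref{main}}

We first construct $\theta$. Throughout, $j\geq2$.

The field $k_{j+2}$ has degree $4$ over $k_j$. Choose a basis $1,e_1,e_2,e_3$
of this extension and put
$$W_j=\{y+xe_1+x^2e_2+x^4e_3:\ x,y\in k_j\}.$$
Since the characteristic is $2$, this is an additive subgroup of $k_{j+2}$. It
contains $k_j$ and has $q_j^2=q_{j+1}$ elements.

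Let $L_2\subset L_3\subset\cdots$ be vector spaces over $\F_2$ with
$|L_j|=q_j$, and let $L$ be their union. Choose additive bijections
$\iota_j:L_j\to k_j$ as follows. The maps $\iota_2$ and $\iota_3$ are
arbitrary, and $\iota_{j+2}$ is chosen so that
\begin{equation}\label{interlock}
\iota_{j+2}|_{L_j}=\iota_j,\qquad\iota_{j+2}(L_{j+1})=W_j.
\end{equation}
This is possible because the flags $L_j\subset L_{j+1}\subset L_{j+2}$ and
$k_j\subset W_j\subset k_{j+2}$ have the same dimensions over $\F_2$. The
$\iota_j$ with $j$ even define an isomorphism $\iota_A:L\to k$. Those with $j$
odd define an isomorphism $\iota_B:L\to k$. We put
$\theta=\iota_B\circ\iota_A^{-1}$. Thus $\Gamma=A*_LB$, where $l\in L$ is
identified with $u(\iota_A(l))\in A$ and with $u(\iota_B(l))\in B$.

Let $S_j$ be the subgroup $SL_2(k_j)$ of $A$ if $j$ is even, and the subgroup
$SL_2(k_j)$ of $B$ if $j$ is odd. Then
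\begin{equation}\label{inclusions}
S_j\subset S_{j+2},\qquad L_{j+1}\subset S_{j+1}\cap S_{j+2}.
\end{equation}
Inside $S_{j+2}=SL_2(k_{j+2})$, the subgroup $L_{j+1}$ is $u(W_j)$. Define
$$\mu_j=\begin{cases}m_{S_j}*m_{S_{j+1}}&\text{if $j$ is even,}\\
m_{S_{j+1}}*m_{S_j}&\text{if $j$ is odd.}\end{cases}$$
The factor from $A$ is always on the left, and $\mu_{j+1}$ is obtained from
$\mu_j$ by replacing $S_j$ with $S_{j+2}$. Clearly
$\max_g\mu_j(g)\leq|S_j|^{-1}$. So the next theorem says that $(\mu_j)$ is
Schur--Cauchy.

\begin{thm}\label{precise}
For every function $c$ on $\Gamma$ with $\|\sch{c}\|<\infty$ there is
$c_\infty\in\C$ such that
$$|\mu_j(c)-c_\infty|\leq3q_j^{-1/2}\|\sch{c}\|\quad\text{for all }j\geq2.$$
\end{thm}

Its proof rests on the functions
$$\Delta_j=(m_{S_j}-m_{S_{j+2}})*m_{L_{j+1}},$$
which are supported on the finite group $S_{j+2}$.

\begin{prop}\label{explicit}
$\|\Delta_j\|\leq2(q_j-1)^{-1/2}$.
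\end{prop}

\noindent{\bf Proof of Theorem~\ref{main} by Theorem~\ref{precise} and
Proposition~\ref{explicit}.}
Let $H\subset S_{j+2}$ be the subgroup generated by $S_j$ and $L_{j+1}$, and
put $p=m_H-m_{S_{j+2}}$. This is a projection, and $\Delta_j*p=p$. Since
$q_j\geq16$, we have $\|\Delta_j\|<1$. Hence $p=0$, that is, $H=S_{j+2}$. By
\eqref{inclusions}, $S_{j+2}$ is contained in the group generated by $S_j$ and
$S_{j+1}$. By induction, $\Gamma$ is generated by the finite groups $S_2$ and
$S_3$.

Now let $\rho:\Gamma\to\Lambda$ be a non-trivial homomorphism. The groups $A$
and $B$ are simple. If $\ker\rho$ contained one of them, it would contain $L$,
and hence the other one as well. So $\rho$ is injective on $A$ and on $B$.
Therefore $\rho_*\mu_j\leq|S_j|^{-1}$ everywhere. By Theorem~\ref{precise} and
Proposition~\ref{obstacle}, $\Lambda$ does not have the AP. \qed

\noindent{\bf Proof of Theorem~\ref{precise} by Proposition~\ref{explicit}.}
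Let $F$ be a finite subgroup of $\Gamma$. For $f\in\C F$ we have
$f*m_F=(\sum_hf(h))m_F$, so $|\sum_hf(h)|\leq\|f\|$. Multiplying by a group
element changes neither the sum nor the norm. So the same inequality holds for
every function supported on a left or right coset of $F$. For $\Delta\in\C F$
and $g\in\Gamma$ we obtain
$$|(\Delta*\delta_g)(c)|\leq\|c\cdot(\Delta*\delta_g)\|
\leq\|\sch{c}\|\,\|\Delta\|,$$
and likewise for $\delta_g*\Delta$. Averaging over $g$ gives, for every
finitely supported probability measure $\nu$,
\begin{equation}\label{coset}
|(\Delta*\nu)(c)|\leq\|\sch{c}\|\,\|\Delta\|,\qquad
|(\nu*\Delta)(c)|\leq\|\sch{c}\|\,\|\Delta\|.
\end{equation}

Since $L_{j+1}\subset S_{j+1}$, the measure $m_{S_{j+1}}$ is unchanged by
convolution with $m_{L_{j+1}}$ on either side. Hence
$$\mu_j-\mu_{j+1}=\begin{cases}\Delta_j*m_{S_{j+1}}&\text{if $j$ is even,}\\
m_{S_{j+1}}*\Delta_j^*&\text{if $j$ is odd,}\end{cases}$$
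where $\Delta_j^*=m_{L_{j+1}}*(m_{S_j}-m_{S_{j+2}})$ is the adjoint of
$\Delta_j$. By \eqref{coset} and Proposition~\ref{explicit},
$$|\mu_j(c)-\mu_{j+1}(c)|\leq2(q_j-1)^{-1/2}\|\sch{c}\|
\leq\tfrac94q_j^{-1/2}\|\sch{c}\|.$$
Finally $q_{j+1}^{-1/2}\leq\frac14q_j^{-1/2}$, so
$\sum_{i\geq j}\frac94q_i^{-1/2}\leq3q_j^{-1/2}$. \qed

It remains to prove Proposition~\ref{explicit}. Fix $j$, and write
$$q=q_j,\quad K=k_j,\quad K'=k_{j+2},\quad W=W_j,\quad
S=SL_2(K),\quad G=SL_2(K').$$
Let $U$ and $U^-$ be the upper and lower unipotent subgroups of $G$, and let
$P$ be the upper triangular subgroup. Part (b) of the next lemma will only be
used in section 4.

\begin{lem}\label{scattered}
(a) Let $\chi$ be a non-trivial additive character of $K'$. There are at most
three elements $s\in K^\times$ such that $\chi$ is trivial on $sW$.

(b) If $w\in W\setminus K$ and $s\in K\setminus\{0,1\}$, then $sw\notin W$.
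\end{lem}

\noindent{\bf Proof.} (a) Put $\psi(y)=(-1)^{{\rm Tr}_{K/\F_2}(y)}$ for
$y\in K$. There is a non-zero vector $(a_0,a_1,a_2,a_3)\in K^4$ such that
$$\chi(y_0+y_1e_1+y_2e_2+y_3e_3)=\psi(a_0y_0+a_1y_1+a_2y_2+a_3y_3).$$
If $a_0\neq0$, then $\chi$ is non-trivial on $K$, which lies in every $sW$. So
assume $a_0=0$. Since $\psi(y^2)=\psi(y)$,
$$\chi\big(s(y+xe_1+x^2e_2+x^4e_3)\big)
=\psi\big((a_1^4s^4+a_2^2s^2+a_3s)\,x^4\big).$$
The map $x\mapsto x^4$ is a bijection of $K$. So $\chi$ is trivial on $sW$
only if $a_1^4s^4+a_2^2s^2+a_3s=0$. This polynomial in $s$ is non-zero, has
degree at most $4$, and vanishes at $0$.

(b) Write $w=y+xe_1+x^2e_2+x^4e_3$ with $x\neq0$. If $sw\in W$, the
coefficients of $e_1$ and $e_2$ give $(sx)^2=sx^2$. Hence $s^2=s$, which is
excluded. \qed

\begin{lem}\label{angle}
Let $\pi$ be a unitary representation of $G$ without non-zero invariant
vectors. Then $\|\pi(m_S)\pi(m_U)\|^2\leq1/q$.
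\end{lem}

\noindent{\bf Proof.} Put $N=|K'|=q^4$. If $v\in U^-$ has lower left entry
$z\neq0$, then $UvU$ is the set of all $N^2$ elements of $G$ with lower left
entry $z$. These sets partition $G\setminus P$. Since $[G:P]=N+1$,
$$m_U*m_{U^-}*m_U=\frac1Nm_U+\frac{N-1}{N}m_{G\setminus P},\qquad
m_{G\setminus P}=\frac{(N+1)m_G-m_P}{N}.$$
As $\pi(m_G)=0$, we get
$$0\leq\pi(m_U)\pi(m_{U^-})\pi(m_U)
=\frac1N\pi(m_U)-\frac{N-1}{N^2}\pi(m_P)\leq\frac1N.$$
Thus $\|\pi(m_{U^-})\pi(m_U)\|\leq q^{-2}$.

Let $\eta$ be a $U$-invariant unit vector, and let $g\in G\setminus P$. By the
Bruhat decomposition, $g=g_1g_2$ with $g_1\in U$ and $g_2Ug_2^{-1}=U^-$. The
vector $\pi(g_2)\eta$ is $U^-$-invariant, so
$$|\langle\pi(g)\eta,\eta\rangle|=|\langle\pi(g_2)\eta,\eta\rangle|
\leq q^{-2}.$$
Since $S\cap P$ has index $q+1$ in $S$,
$$\|\pi(m_S)\eta\|^2=\frac1{|S|}\sum_{g\in S}\langle\pi(g)\eta,\eta\rangle
\leq\frac1{q+1}+\frac q{q+1}\cdot\frac1{q^2}=\frac1q.$$
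\qed

\noindent{\bf Proof of Proposition~\ref{explicit}.}
The norm of $\Delta_j$ in $C^*_r(\Gamma)$ equals its norm in $C^*_r(G)$. This
is the maximum of $\|\pi(\Delta_j)\|$ over the irreducible representations
$\pi$ of $G$. The trivial representation gives $0$. If $\pi$ is non-trivial,
then $\pi(\Delta_j)=\pi(m_S)\pi(m_{u(W)})$. Passing to the adjoint, it
suffices to show that every $S$-invariant unit vector $\xi$ satisfies
$$\|\pi(m_{u(W)})\xi\|^2\leq\frac4{q-1}.$$

Decompose $\xi=\sum_\chi\xi_\chi$ over the additive characters $\chi$ of $K'$,
where $\pi(u(x))\xi_\chi=\chi(x)\xi_\chi$. Then
$$\|\pi(m_{u(W)})\xi\|^2
=\|\pi(m_U)\xi\|^2+\sum_{\chi\neq1,\ \chi|_W=1}\|\xi_\chi\|^2.$$
The first term is at most $1/q$ by Lemma~\ref{angle}.

For the second term, let $s\in K^\times$. Write $s=t^2$ with $t\in K$, and put
$d={\rm diag}(t,t^{-1})\in S$. We have $du(x)d^{-1}=u(sx)$ and
$\pi(d)\xi=\xi$. Hence $\pi(d^{-1})\xi_\chi=\xi_{\chi(s\,\cdot)}$, and these
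two vectors have the same norm. Averaging over $s$ and using
Lemma~\ref{scattered}(a), we obtain
$$\sum_{\chi\neq1,\ \chi|_W=1}\|\xi_\chi\|^2
=\sum_{\chi\neq1}\frac{\#\{s\in K^\times:\chi|_{sW}=1\}}{q-1}\,\|\xi_\chi\|^2
\leq\frac3{q-1}.$$
The sum of the two terms is at most $4/(q-1)$. \qed

\section{Proof of Theorem~\ref{biexact}}

We recall the definitions. Let $\Lambda$ be a countable group. A compact
$\Lambda$-space $X$ is amenable if there are continuous maps
$\eta_n:X\to\Prob(\Lambda)$ such that
$\sup_x\|s\eta_n(x)-\eta_n(sx)\|_1\to0$ for every $s\in\Lambda$. The group
$\Lambda$ is exact if and only if its translation action on $\beta\Lambda$ is
amenable. It is bi-exact if it is exact and there is a map
$\eta:\Lambda\to\Prob(\Lambda)$ such that
$$\lim_{x\to\infty}\|\eta(sxt)-s\eta(x)\|_1=0\quad\text{for all }
s,t\in\Lambda.$$
We use the following two results.

\begin{lem}\label{corona}
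{\rm(\cite[Proposition 15.2.3]{BO})} A countable group $\Lambda$ is bi-exact
if and only if the action of $\Lambda\times\Lambda$ on
$\beta\Lambda\setminus\Lambda$ by left and right translations is amenable.
\end{lem}

\begin{lem}\label{ozawa}
{\rm(\cite[Proposition 11]{OzRel})} Let $\Lambda$ be a countable group, $X$
and $Y$ compact $\Lambda$-spaces, and $V$ a countable $\Lambda$-set. Suppose
that there are Borel maps $\zeta_n:X\to\Prob(V)$ with
$\sup_x\|s\zeta_n(x)-\zeta_n(sx)\|_1\to0$ for every $s\in\Lambda$. Suppose
also that $Y$ is amenable for the stabilizer of each point of $V$. Then
$X\times Y$ is an amenable $\Lambda$-space.
\end{lem}

Let $Z=\beta\Gamma\setminus\Gamma$ be the space of free ultrafilters on
$\Gamma$. Let $T$ be the Bass--Serre tree of $\Gamma$. Its set of vertices is
$V=\Gamma/A\sqcup\Gamma/B$, and the edge $gL$ joins $gA$ to $gB$.

\begin{prop}\label{orientation}
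One can attach to every $\omega\in Z$ an orientation $o_\omega$ of the edges
of $T$ with the following properties.
\begin{itemize}
\item[(i)] At each vertex, at most one edge points away from the vertex.
\item[(ii)] $o_{s\omega t}=s\cdot o_\omega$ for all $s,t\in\Gamma$.
\item[(iii)] The direction of each edge is a Borel function of $\omega$.
\end{itemize}
\end{prop}

\noindent{\bf Proof of Theorem~\ref{biexact} by
Proposition~\ref{orientation}.}
For $\omega\in Z$ and $v\in V$, define a sequence of vertices as follows. Put
$v_0=v$. If an edge points away from $v_i$, let $v_{i+1}$ be its other end;
otherwise put $v_{i+1}=v_i$. This is well defined by (i). Set
$$\zeta_n(\omega,v)=\frac1n\sum_{i=0}^{n-1}\delta_{v_i}\in\Prob(V).$$
By (iii), this is a Borel function of $\omega$. If an edge points from $v$ to
$v'$, the sequence of $v'$ is the shifted sequence of $v$. Hence
$\|\zeta_n(\omega,v)-\zeta_n(\omega,v')\|_1\leq2d(v,v')/n$ for all vertices
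$v,v'$. Fix $v$. By (ii),
$\zeta_n(s\omega t,v)=s\zeta_n(\omega,s^{-1}v)$, so
$$\sup_{\omega\in Z}\|\zeta_n(s\omega t,v)-s\zeta_n(\omega,v)\|_1
\leq\frac{2d(v,sv)}n.$$
This is the first hypothesis of Lemma~\ref{ozawa} for
$\Lambda=\Gamma\times\Gamma$ and $X=Z$, where the second factor of $\Lambda$
acts trivially on $V$.

We check the second hypothesis for $Y=Z$. The stabilizer of a vertex is
$C\times\Gamma$, where $C$ is a conjugate of $A$ or $B$, and so is locally
finite. The group $\Gamma$ is exact \cite{Dyk}, so its action on $Z$ by right
translations is amenable. Let $\eta:Z\to\Prob(\Gamma)$ be continuous and
almost equivariant for this action. For a finite subgroup $C_0\subset C$,
consider
$$\omega\longmapsto m_{C_0}\otimes\frac1{|C_0|}\sum_{h\in C_0}\eta(h\omega)
\ \in\Prob(C\times\Gamma).$$
This map is continuous and exactly $C_0$-equivariant. It is almost equivariant
for the second factor, with no larger error than $\eta$. So $Z$ is an amenable
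$(C\times\Gamma)$-space.

By Lemma~\ref{ozawa}, $Z\times Z$ is an amenable
$(\Gamma\times\Gamma)$-space. So is its diagonal, which is isomorphic to $Z$.
We conclude by Lemma~\ref{corona}. \qed

For $l\in L$, let $\ell(l)$ be the least $j\geq2$ such that $l\in L_j$. We
call it the level of $l$.

\begin{lem}\label{parity}
Let $a\in A\setminus L$. Only finitely many $l\in L$ are such that $l$ and
$a^{-1}la$ both lie in $L$ and have odd level. The same holds for
$a\in B\setminus L$, with even level in place of odd level.
\end{lem}

\noindent{\bf Proof.} Let $a\in A\setminus L$. A non-trivial element of $L$
fixes exactly one line in $k^2$, namely the first coordinate axis. So if $a$
is not upper triangular, then $a^{-1}la\in L$ forces $l=1$.

Suppose that $a$ is upper triangular, with diagonal entries $t,t^{-1}$. Then
$t\neq1$, because $a\notin L$. We have $\iota_A(a^{-1}la)=s\,\iota_A(l)$ with
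$s=t^{-2}$, and $s\neq1$ because the characteristic is $2$. Let $l$ have odd
level $j+1$, with $j$ so large that $s\in k_j$. By \eqref{interlock},
$\iota_A(l)\in W_j\setminus k_j$. By Lemma~\ref{scattered}(b),
$s\,\iota_A(l)\in k_{j+2}\setminus W_j$. So $a^{-1}la$ has level $j+2$, which
is even. Only finitely many elements have level below a given bound, so the
first assertion follows. For $B$ the proof is the same, with $j$ odd. \qed

\noindent{\bf Proof of Proposition~\ref{orientation}.}
Fix $\omega\in Z$. We say that a property of $x\in\Gamma$ holds almost surely
if the set of $x$ satisfying it belongs to $\omega$. Call an edge $e$
\emph{stationary} if there is an edge $e'$ such that $xe'=e$ almost surely.
Such an $e'$ is unique.

Suppose that $e$ is not stationary, and choose any edge $e'$. Almost surely
$xe'\neq e$. So $xe'$ lies almost surely on one particular side of $e$, and we
orient $e$ towards this side. The result does not depend on $e'$. Indeed, if
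$xe'$ and $xe''$ lie on different sides of $e$, then $x^{-1}e$ is one of the
finitely many edges between $e'$ and $e''$. If this held almost surely, $e$
would be stationary.

Suppose that $e=gL$ is stationary, with $e'=h^{-1}L$. Almost surely
$$x=g\,l(x)\,h,\qquad l(x)\in L.$$
Since $\omega$ is free, $\ell(l(x))\to\infty$ along $\omega$. The parity of
$\ell(l(x))$ is almost surely constant. We orient $e$ towards $gA$ if it is
even, and towards $gB$ if it is odd. Another choice of the representatives
$g,h$ multiplies $l(x)$ by fixed elements of $L$. This does not change the
level once the level is large, so the orientation is well defined.

We check (ii). Replacing $x$ by $sxt$ replaces $e$ by $se$ and $e'$ by
$t^{-1}e'$. In the stationary case it replaces $(g,h)$ by $(sg,ht)$ and leaves
$l(x)$ unchanged. So (ii) holds in both cases. For (iii), recall that the
ultrafilters containing a given subset of $\Gamma$ form a clopen set. The
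direction of an edge is determined by countably many conditions of this form.

It remains to prove (i). Suppose that two distinct edges $e,f$ both point away
from a vertex $v$.

If neither is stationary, then almost surely $xe'$ lies beyond $e$ and beyond
$f$, as seen from $v$. These two parts of $T$ are disjoint, so this is
impossible.

Suppose that $e$ is stationary and $f$ is not. Take $e'$ with $xe'=e$ almost
surely, and use it to orient $f$. Then $f$ points to the side containing $e$,
that is, towards $v$. This is a contradiction.

Suppose finally that both are stationary. By (ii) we may assume that $e=L$ and
that $v$ is $A$ or $B$. Say $v=A$, so that $f=aL$ with $a\in A\setminus L$.
There are $h,h'\in\Gamma$ such that almost surely $x\in Lh\cap aLh'$. Choose
one element $x_0$ of this intersection. Then $Lh=Lx_0$ and
$aLh'=aLa^{-1}x_0$. So almost surely
$$x=l(x)\,x_0=a\,\big(a^{-1}l(x)a\big)\,a^{-1}x_0,\qquad
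l(x)\in L,\quad a^{-1}l(x)a\in L.$$
Both edges point away from $A$. By definition, this means that $l(x)$ and
$a^{-1}l(x)a$ almost surely have odd level. Since $\omega$ is free, there are
infinitely many such $l(x)$, which contradicts Lemma~\ref{parity}. The case
$v=B$ is the same, with even levels. \qed

\end{document}
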